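\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\av}[1]{\left[#1\right]_\theta}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Cov}{Cov}

\title[Removable singularities without area bounds]{Removable singularities of stable minimal hypersurfaces without area bounds}
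\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that closed sets of small positive Hausdorff dimension are removable for two-sided stable minimal immersions in $\R^4$, $\R^5$ and $\R^6$, with no assumption of properness or finite area, and deduce that complete embedded minimal hypersurfaces with quadratic curvature decay in these spaces are proper.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be an open ball in $\R^{n+1}$, or all of $\R^{n+1}$, and let $S\subset B$ be relatively closed. An immersion $F:M^n\to B\setminus S$ of a manifold without boundary is \emph{complete outside $S$} if every divergent path of finite length in $M$ has image converging to a point of $S\cup\partial B$. A two-sided minimal immersion is \emph{stable} if
\[
\int_M|A|^2\psi^2\le\int_M|\nabla\psi|^2\qquad\text{for all }\psi\in C_c^\infty(M).
\]
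The removable singularity problem asks whether such an immersion must extend smoothly across a small set $S$. We consider it when nothing is known about the area, so that infinitely many sheets of $M$ may wind around $S$. Put
\[
s_3=s_4=\tfrac1{10},\qquad s_5=\tfrac1{100}.
\]

\begin{theorem}\label{thm:main}
Let $3\le n\le5$, and let $S\subset B_1\subset\R^{n+1}$ be relatively closed with $\cH^{s_n}(S)=0$. If $F:M^n\to B_1\setminus S$ is a two-sided stable minimal immersion that is complete outside $S$, then
\[
|A|(x)\,(1-|F(x)|)\le C(n)\qquad\text{for all }x\in M.
\]
Moreover, $M$ extends across $S$: each $F(x)$ is the center of a smooth minimal graph of radius $c(n)(1-|F(x)|)$ whose part outside $S$ lifts to a neighborhood of $x$ in $M$.
\end{theorem}

The set $S$ may be a point, any closed countable set, or a Cantor set of small positive dimension. For $S=\varnothing$ the estimate is equivalent to the stable Bernstein theorem. That theorem is due to do Carmo--Peng, Fischer-Colbrie--Schoen and Pogorelov in $\R^3$ \cite{dCP,FCS,P}, Chodosh--Li in $\R^4$ \cite{CL:R4}, Chodosh--Li--Minter--Stryker in $\R^5$ \cite{CLMS}, Mazet in $\R^6$ \cite{Mazet}, and Hong--Li--Wang in $\R^7$ \cite{HLW}. When $S\neq\varnothing$, it only gives a bound for $|A|$ that degenerates at $S$.

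Singular sets are allowed in the regularity theorems of Schoen--Simon \cite{SS} and Wickramasekera \cite{W}, and in those of Bellettini \cite{B} and Minter--Xiao \cite{MX} for immersions. These concern proper immersions or varifolds, and their estimates depend on the area.

Isolated singularities of stable hypersurfaces were studied by Gulliver--Lawson \cite{GL}. Meeks--P\'erez--Ros \cite{MPR} and Colding--Minicozzi \cite{CM5} proved, without area bounds, that a stable surface in $\R^3$ which is complete outside one point is flat. This \emph{stability lemma} underlies the theory of singular minimal laminations in three-manifolds. Letting the radius of the ball tend to infinity in Theorem \ref{thm:main} gives a stronger form of it in the next three dimensions.

\begin{corollary}\label{cor:bernstein}
Let $3\le n\le5$, and let $S\subset\R^{n+1}$ be closed with $\cH^{s_n}(S)=0$. A connected, two-sided stable minimal immersion $M^n\to\R^{n+1}\setminus S$ that is complete outside $S$ has image in a hyperplane.
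\end{corollary}

Meeks--P\'erez--Ros \cite{MPR} also showed that stable minimal laminations of three-manifolds extend across closed countable sets. The Euclidean counterpart in higher dimensions is the following.

\begin{corollary}\label{cor:lam}
Let $n$ and $S$ be as in Theorem \ref{thm:main}, and let $\cL$ be a codimension one minimal lamination of $B_1\setminus S$. If the universal cover of every leaf is stable, then the closure of $\cL$ in $B_1$ is a minimal lamination of $B_1$. For arbitrary $\cL$, this conclusion holds for the union of the limit leaves.
\end{corollary}

Our last result has no stability hypothesis. By the quadratic curvature decay theorem of \cite{MPR}, a complete embedded minimal surface in $\R^3$ with $|A|\le\Lambda/|x|$ has finite total curvature, so it is proper and has quadratic area growth. In higher dimensions the total curvature can be infinite, as for the smooth hypersurfaces asymptotic to the Simons cone. Also, without a curvature hypothesis, complete embedded minimal hypersurfaces need not be proper (see the examples of Aryan--McWeeney discussed in \cite{AM}).

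\begin{theorem}\label{thm:decay}
Let $3\le n\le5$. Suppose that $M^n\subset\R^{n+1}$ is a complete, connected, embedded minimal hypersurface with $|A|(x)\le\Lambda/(1+|x|)$. Then $M$ is properly embedded. If $k\le\infty$ is its number of ends, then
\[
\cH^n(M\cap B_R)\le C(n,\Lambda)\min\{k,\log R\}\,R^n\qquad\text{for all }R\ge2.
\]
In particular, $M$ has Euclidean volume growth if it has finitely many ends.
\end{theorem}

\begin{remark}\label{rem:sharp}
Theorem \ref{thm:main} fails for a single point when $n=2$, because of branch points, and when $n\ge7$, because of the Simons cone. Products of branched surfaces with $\R^{n-2}$ show that it fails for sets of dimension $n-2$. The exponents $s_n$ are not claimed to be optimal. We do not settle the case $n=6$, nor the case of sets with dimension between $s_n$ and $n-2$.

For $n\ge3$, a translate $\mathcal C$ of a suitably scaled catenoid lies in the slab $\{1<x_{n+1}<3\}$. The union of $\{x_{n+1}=0\}$ with the hypersurfaces $4^j\mathcal C$, $j\in\mathbf Z$, is a lamination of $\R^{n+1}\setminus\{0\}$ with $|A|\le\Lambda/|x|$ that does not extend across $0$. So, in contrast with dimension three \cite{MPR}, this curvature bound cannot replace stability in Corollary \ref{cor:lam}. The union over $j\ge0$ has volume growth $R^n\log R$. We do not know whether a connected hypersurface can attain this rate in Theorem \ref{thm:decay}.
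\end{remark}

\subsection{Discussion of results and methods}
The main step is an area bound, and its source is the idea of Chodosh--Li--Minter--Stryker \cite{CLMS}, which builds on \cite{CL:aniso}. If $g$ is the induced metric of a stable minimal hypersurface, then the Gulliver--Lawson metric $|x|^{-2}g$ has positive bi-Ricci curvature in a spectral sense. Gromov's $\mu$-bubbles \cite{Gromov} in this metric then have spectrally positive Ricci curvature, and hence bounded volume. Bi-Ricci curvature was introduced by Shen--Ye \cite{ShenYe} and used with $\mu$-bubbles by Xu \cite{Xu}. For $n=5$ we use Mazet's weighted form of this curvature \cite{Mazet}, with slightly different constants, together with the volume comparison of Antonelli--Xu \cite{AX}.

The factor $|x|^{-1}$ sends one point to infinity, whereas we must send all of $S$ to infinity. We replace it by a power of a Riesz-type potential,
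\[
\rho=\Big(\sum_i\ell_i^{s}\,(|x-y_i|^2+\ell_i^2)^{-p/2}\Big)^{\frac1{p-s}},
\]
where the points $y_i$ and scales $\ell_i$ come from efficient coverings of $S$. Relations between conformal factors, potentials and the size of singular sets are familiar for scalar curvature \cite{SY}. Here more is needed, since bi-Ricci curvature involves the full Hessian of $\log\rho$. Our observation is that the relevant curvature quantity is strictly concave in $\nabla\log\rho$. This concavity absorbs the interaction between different centers, so that the inequality of \cite{CLMS} can be averaged over them.

A second difficulty is that $(M,\rho^2g)$ may have infinitely many ends, so a $\mu$-bubble may have arbitrarily many components. In \cite{CLMS} this is excluded by the one-end theorem of Cao--Shen--Zhu \cite{CSZ}, which requires completeness. We prove a local, weighted version of that theorem: all but one of the components cut off parabolic pieces, which contribute nothing to the first variation formula. This gives the area bound. The curvature estimate then follows from the method of Schoen--Simon--Yau \cite{SSY}, with a truncation to pass across $S$.

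For Theorem \ref{thm:decay}, two nearby sheets of an embedded hypersurface produce a stable blow-down, which is flat by Corollary \ref{cor:bernstein}. We follow such pairs of sheets inward until they separate, and count how many can separate at each scale.

\subsection{Organization}
Section \ref{sec:not} fixes notation. The conformal metric is constructed in Section \ref{sec:conf}, and its $\mu$-bubbles are studied in Section \ref{sec:mu}. Section \ref{sec:area} contains the area bound. Theorem \ref{thm:main} and Corollary \ref{cor:lam} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:decay} in Section \ref{sec:decay}.

\section{Notation and Conventions}\label{sec:not}

We write $x$ for the position vector, and regard functions on $\R^{n+1}$ as functions on $M$. The second fundamental form is $A(X,Y)=-\langle\nabla_XY,\nu\rangle$. Integrals and derivatives refer to the induced metric $g$ unless they carry a tilde. The positive constants $c,C$ depend only on $n$ and may change from line to line.

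The following parameters are fixed throughout. In each row, $s=s_n$ and $\kappa=p/(p-s)$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc}
n&a&\alpha&s&p&\kappa\\\hline
3,\,4&1&1&1/10&3/5&6/5\\
5&9/8&15/16&1/100&11/100&11/10
\end{array}
\]
For an orthonormal basis $e_1,\dots,e_n$ with sectional curvatures $K_{ij}$, the weighted bi-Ricci curvature is
\[
\cB(e_1,e_2)=\Ric(e_1,e_1)+\alpha\sum_{j\ge3}K_{2j}.
\]
The least eigenvalue of the Ricci tensor is denoted by $\lambda_{\Ric}$.

A connected two-sided minimal immersion into $\R^{n+1}$ is stable if and only if there is a function $u_0>0$ with $\Delta u_0+|A|^2u_0=0$ \cite[Theorem 1]{FCS}. The proof uses an exhaustion by compact domains and does not need completeness. Stability therefore passes to covering spaces. So does completeness outside $S$.

In Sections \ref{sec:conf}--\ref{sec:area} we assume:
\begin{itemize}
\item $S\subset\overline{B_1}$ is compact and $\cH^s(S)=0$;
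\item $F:M\to B_1\setminus S$ is a connected, simply connected, stable minimal immersion that is complete outside $S$;
\item $\lambda\in(0,1)$ is a parameter.
\end{itemize}
The constants $c,C$ are independent of $\lambda$ until it is fixed in Section \ref{sec:area}.

\section{Conformal Change near the Singular Set}\label{sec:conf}

The goal of this section is the following statement.

\begin{theorem}\label{thm:conf}
There are smooth positive functions $\rho=e^\phi$ and $m$ on $B_1\setminus S$, a smooth positive function $u$ on $M$, and a constant $\delta_0=\delta_0(n)>0$ with these properties.
\begin{enumerate}
\item[(i)] We have $\rho\ge c/(\lambda+|x|)$ and $m\ge c\rho$. Moreover $\rho\to\infty$ at $S$, and $\int_\gamma\rho=\infty$ for every path $\gamma$ that converges to a point of $S$.
\item[(ii)] On $M$,
\[
|\nabla\phi|\le\kappa m,\qquad-\Delta\phi\ge cm^2,\qquad-\Delta\phi\ge\frac{n-2}{\kappa}|\nabla\phi|^2.
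\]
\item[(iii)] In the metric $\tilde g=\rho^2g$, every orthonormal pair satisfies
\[
\tilde\cB(\tilde e_1,\tilde e_2)-a\,u^{-1}\tilde\Delta u\ge\delta_0.
\]
\end{enumerate}
\end{theorem}

By (i), the metric
\begin{equation}\label{eq:complete}
\check g=(1-|x|)^{-2}\tilde g
\end{equation}
is complete on $M$. Indeed, a divergent path of finite $\check g$-length would have finite $g$-length. It would then converge to $S\cup\partial B_1$, and in either case its $\check g$-length would be infinite.

\subsection{The conformal factor}
We choose pairs $(y_i,\ell_i)\in\R^{n+1}\times(0,\infty)$ in finite generations. Generation $0$ consists of the pairs $(0,2^j\lambda)$ with $j\ge0$ and $2^j\lambda\le2$. If $S=\varnothing$ we stop here. Let $\ell^{(k)}$ denote the smallest $\ell_i$ in generation $k$.

For $k\ge1$, cover $S$ by finitely many disjoint half-open dyadic cubes, each meeting $S$, whose side lengths satisfy
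\begin{equation}\label{eq:small}
\sum\ell_i^s\le\tfrac12(\ell^{(k-1)})^s.
\end{equation}
If a dyadic cube $Q$ contains cubes of the cover with $\sum\ell_i^s>\ell(Q)^s$, replace them by $Q$. This reduces both the sum and the number of cubes. After finitely many steps,
\begin{equation}\label{eq:dyadic}
\sum_{Q_i\subset Q}\ell_i^s\le\ell(Q)^s\qquad\text{for every dyadic cube }Q.
\end{equation}
Generation $k$ consists of the centers and side lengths of the resulting cubes. Summing over all generations, we set
\[
r_i=(|x-y_i|^2+\ell_i^2)^{1/2},\qquad U=\sum_i\ell_i^sr_i^{-p},\qquad\rho=U^{\frac1{p-s}}.
\]
Since $\sum\ell_i^s<\infty$ and the centers accumulate only on $S$, the series converges with all its derivatives away from $S$. For quantities $f_i$ we write
\[
\av{f}=\sum_i\theta_if_i,\qquad\theta_i=U^{-1}\ell_i^sr_i^{-p},
\]
and we define $m^2=\av{r^{-2}}$.

\begin{proposition}\label{prop:factor}
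Part (i) of Theorem \ref{thm:conf} holds.
\end{proposition}

\begin{proof}
Given $x\in B_1$, generation $0$ contains a pair with $\ell_i$ and $r_i(x)$ both comparable to $\lambda+|x|$. Its term alone gives $\rho\ge c/(\lambda+|x|)$.

Let $z\in S$, and let $\ell$ be the side of the cube of generation $k\ge1$ that contains $z$. The corresponding term gives $\rho\ge c/\ell$ on $B_\ell(z)$. Hence $\rho\to\infty$ at $z$. A path converging to $z$ crosses $B_\ell(z)\setminus B_{\ell/2}(z)$ for all large $k$. These annuli are disjoint, and each contributes at least $c$ to $\int\rho$.

Next, we claim that for every $x$ and every $t>0$,
\begin{equation}\label{eq:packing}
\sum_{r_i(x)\le t}\ell_i^s\le Ct^s.
\end{equation}
Only pairs with $\ell_i\le t$ and $|x-y_i|\le t$ occur. Let $k$ be the first generation with $\ell^{(k)}\le t$. Earlier generations do not contribute. By \eqref{eq:small}, all later ones together contribute at most $(\ell^{(k)})^s\le t^s$. Generation $k$ contributes at most $Ct^s$. For $k=0$ this is a geometric series. For $k\ge1$ it follows from \eqref{eq:dyadic}, because the relevant cubes lie in boundedly many dyadic cubes with side in $[t,2t)$.

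As $p>s$, summing \eqref{eq:packing} over dyadic ranges gives $\sum_{r_i>t}\ell_i^sr_i^{-p}\le Ct^{s-p}$. This is at most $U/2$ when $t=C'/\rho(x)$ for a suitable $C'$. So the indices with $r_i\le t$ carry at least half of the weight $\theta$, and $m^2\ge\frac12t^{-2}\ge c\rho^2$.
\end{proof}

\subsection{Derivatives along the hypersurface}
Put $\xi_i=\nabla\log r_i$ and $\sigma_i=r_i^{-2}\langle x-y_i,\nu\rangle$. Since $\Hess(\frac12r_i^2)=g-\langle x-y_i,\nu\rangle A$, we have
\begin{equation}\label{eq:hesslog}
\Hess\log r_i=r_i^{-2}g-2\xi_i\otimes\xi_i-\sigma_iA,\qquad|\xi_i|^2+\sigma_i^2\le r_i^{-2}.
\end{equation}
Let $\bar\xi=\av\xi$ and $\Cov=\av{(\xi-\bar\xi)\otimes(\xi-\bar\xi)}\ge0$. Differentiating $\phi=\frac\kappa p\log U$ gives
\begin{equation}\label{eq:dphi}
\nabla\phi=-\kappa\bar\xi,\qquad\Hess\phi=-\kappa\av{\Hess\log r}+\kappa p\Cov.
\end{equation}

\begin{proposition}\label{prop:super}
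Part (ii) of Theorem \ref{thm:conf} holds.
\end{proposition}

\begin{proof}
We have $|\bar\xi|^2\le\av{|\xi|^2}\le m^2$. Tracing \eqref{eq:dphi} and using $\Tr A=0$,
\[
-\Delta\phi=\kappa\big(nm^2-(2+p)\av{|\xi|^2}+p|\bar\xi|^2\big)\ge\kappa\big((n-2-p)m^2+p|\bar\xi|^2\big).
\]
Since $p<1\le n-2$, the right side is at least $cm^2$. It is also at least $\kappa(n-2)|\bar\xi|^2$.
\end{proof}

\subsection{Spectral curvature of the conformal metric}
Let $u=\rho^{-(n-2)/2}u_0$. Fix a $g$-orthonormal basis $\{e_i\}$, and let $\tilde e_i=\rho^{-1}e_i$. Define
\begin{gather*}
b_0=1+\alpha-\tfrac a2(n-2),\qquad b_1=n-2-\alpha,\qquad b_2=\alpha(n-3),\\
\delta=\alpha(n-2)-\tfrac a4(n-2)^2,\qquad T=nb_0+b_1+b_2=2(b_0+b_1+\delta).
\end{gather*}
Their values, together with an auxiliary constant $q$, are as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccccc}
n&b_0&b_1&b_2&\delta&T&q\\\hline
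3&3/2&0&0&3/4&9/2&0\\
4&1&1&1&1&6&1\\
5&1/4&33/16&15/8&9/32&83/16&9/2
\end{array}
\]
In each case $b_1\ge b_2\ge0$, and
\begin{equation}\label{eq:numbers}
\kappa\delta\ge p(b_0+b_1),\qquad\kappa(T-\kappa q)\ge\tfrac14,\qquad(2\kappa-\kappa^2)\delta\ge\tfrac14.
\end{equation}
For a symmetric tensor $P$ and a vector $\xi$, set
\[
\cT(P)=b_0\Tr P+b_1P_{11}+b_2P_{22},\qquad\cG(\xi)=(b_1+\delta)|\xi|^2-b_1\langle\xi,e_1\rangle^2-b_2\langle\xi,e_2\rangle^2.
\]
Note that $\cG(\xi)\ge\delta|\xi|^2$. Finally, let $\cQ=a|A|^2+\cB(e_1,e_2)$.

\begin{proposition}\label{prop:identity}
We have
\[
\rho^2\big(\tilde\cB(\tilde e_1,\tilde e_2)-a\,u^{-1}\tilde\Delta u\big)=\cQ-\cT(\Hess\phi)-\cG(\nabla\phi).
\]
\end{proposition}

\begin{proof}
Sectional curvatures transform by
\[
\rho^2\tilde K_{ij}=K_{ij}-\phi_{ii}-\phi_{jj}+\phi_i^2+\phi_j^2-|\nabla\phi|^2.
\]
Summing,
\[
\rho^2\tilde\cB=\cB-(1+\alpha)\Delta\phi-b_1(\phi_{11}-\phi_1^2)-b_2(\phi_{22}-\phi_2^2)-\big(n-2+\alpha(n-3)\big)|\nabla\phi|^2.
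\]
Also $\rho^2\tilde\Delta u=\Delta u+(n-2)\langle\nabla\phi,\nabla u\rangle$, and the equation for $u_0$ gives
\[
-\rho^2u^{-1}\tilde\Delta u=|A|^2+\tfrac{n-2}2\Delta\phi+\tfrac{(n-2)^2}4|\nabla\phi|^2.
\]
Add $a$ times this identity to the previous one.
\end{proof}

\begin{proposition}\label{prop:Q}
For every $t\in\R$, we have $\cQ-t(b_1A_{11}+b_2A_{22})\ge-qt^2$.
\end{proposition}

\begin{proof}
Write $X=A_{11}$ and $Y=A_{22}$. By the Gauss equation and minimality,
\[
\cB(e_1,e_2)=-\sum_jA_{1j}^2-\alpha\Big(Y^2+XY+\sum_{j\ge3}A_{2j}^2\Big).
\]
The off-diagonal entries are absorbed by $a|A|^2$, and $\sum_{j\ge3}A_{jj}^2\ge(X+Y)^2/(n-2)$. Hence
\[
\cQ\ge a\Big(X^2+Y^2+\frac{(X+Y)^2}{n-2}\Big)-X^2-\alpha Y^2-\alpha XY.
\]
For $n=3$ the right side is $X^2+XY+Y^2\ge0$. For $n=4$ it is $\frac12(X^2+Y^2)\ge t(X+Y)-t^2$. For $n=5$ it is
\[
\tfrac12X^2-\tfrac3{16}XY+\tfrac9{16}Y^2\ge\tfrac{13}{32}X^2+\tfrac{15}{32}Y^2\ge t\big(\tfrac{33}{16}X+\tfrac{15}8Y\big)-\big(\tfrac{1089}{416}+\tfrac{15}8\big)t^2,
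\]
and $\frac{1089}{416}+\frac{15}8<\frac92$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conf}]
Only (iii) remains. Let $E$ be the right side of the identity in Proposition \ref{prop:identity}. Because $\cG$ is a quadratic form,
\[
\av{\cG(\xi)}-\cG(\bar\xi)=\av{\cG(\xi-\bar\xi)}\ge\delta\Tr\Cov.
\]
On the other hand, $\cT(\Cov)\le(b_0+b_1)\Tr\Cov$. By \eqref{eq:dphi} and the first inequality in \eqref{eq:numbers},
\begin{equation}\label{eq:average}
E\ge\av{\cQ+\kappa\cT(\Hess\log r)-\kappa^2\cG(\xi)}.
\end{equation}

We estimate a single term of this average, omitting its index. Since $\kappa<2$ and $b_2\le b_1$,
\[
2\kappa\cT(\xi\otimes\xi)+\kappa^2\cG(\xi)\le\big(2\kappa(b_0+b_1)+\kappa^2\delta\big)|\xi|^2=\big(\kappa T-(2\kappa-\kappa^2)\delta\big)|\xi|^2.
\]
Now use \eqref{eq:hesslog}, Proposition \ref{prop:Q} with $t=\kappa\sigma$, and \eqref{eq:numbers}. The term is at least
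\[
\kappa T(r^{-2}-|\xi|^2)-\kappa^2q\sigma^2+(2\kappa-\kappa^2)\delta|\xi|^2\ge\tfrac14(r^{-2}-|\xi|^2)+\tfrac14|\xi|^2=\tfrac14r^{-2}.
\]
Thus $E\ge\frac14m^2\ge c\rho^2$, which is (iii).
\end{proof}

\section{$\mu$-Bubbles and Their Volume}\label{sec:mu}

We now enclose compact subsets of $M$ by hypersurfaces whose components have bounded volume. The argument follows \cite{CLMS,Mazet}.

\begin{theorem}\label{thm:bubble}
There is $C_0=C_0(n)$ such that the following holds when $C_0\lambda\le\frac12$. Let $K\subset M$ be compact and connected, with $|x|\le\lambda$ on $K$. Then $K$ lies in a connected, relatively compact open set $\Omega\subset M$ with smooth boundary such that
\begin{itemize}
\item $|x|\le C_0\lambda$ on $\overline\Omega$, and
\item every component of $\partial\Omega$ has $\tilde g$-volume at most $C$.
\end{itemize}
\end{theorem}

We will use the following volume comparison of Antonelli--Xu \cite[Theorem 1 and Remark 1]{AX}. The case $d=3$ is \cite[Theorem 5.1]{CLMS}.

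\begin{theorem}\label{thm:AX}
Let $\Sigma^d$ be a closed connected Riemannian manifold with $d\ge3$, and let $0\le\gamma\le\frac{d-1}{d-2}$ and $k>0$. If
\[
\int_\Sigma\gamma|\nabla\psi|^2+\lambda_{\Ric}\psi^2\ge(d-1)k\int_\Sigma\psi^2\qquad\text{for all }\psi\in C^\infty(\Sigma),
\]
then $\Vol(\Sigma)\le k^{-d/2}\Vol(\mathbf S^d)$.
\end{theorem}

\subsection{Second variation}
In the rest of this section all geometric quantities refer to $\tilde g$, and we omit the tildes. For a smooth function $h$, consider the functional $\int_{\partial\Omega}u^a-\int_\Omega hu^a$.

\begin{proposition}\label{prop:second}
There is $\beta=\beta(n)>0$ such that every closed component $\Sigma$ of the boundary of a stable critical point satisfies
\[
\int_\Sigma\frac4{4-a}|\nabla\psi|^2+\alpha\lambda^\Sigma_{\Ric}\psi^2\ge\int_\Sigma\big(\delta_0+\beta h^2-|\nabla h|\big)\psi^2
\]
for all $\psi\in C^\infty(\Sigma)$. Here $\nabla h$ is the full gradient in $M$.
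\end{proposition}

\begin{proof}
Let $e_1$, $\II$ and $H$ be the outward unit normal, second fundamental form and mean curvature of $\Sigma$. Put $Y=e_1(\log u)$. The first variation gives $aY=h-H$. The second variation with normal speed $f$ gives
\[
\int_\Sigma u^a\Big(|\nabla f|^2-af^2\frac{\Delta_\Sigma u}u\Big)\ge\int_\Sigma u^af^2\Big(\Ric(e_1,e_1)-a\frac{\Delta u}u+|\II|^2+aY^2+aHY+e_1(h)\Big).
\]
Take $f=u^{-a/2}\psi$ and put $v=\log u|_\Sigma$. After an integration by parts, the left side is
\[
\int_\Sigma|\nabla\psi|^2+a\psi\langle\nabla\psi,\nabla v\rangle-a\big(1-\tfrac a4\big)\psi^2|\nabla v|^2\le\frac4{4-a}\int_\Sigma|\nabla\psi|^2.
\]

At each point choose a unit vector $e_2$ realizing $\lambda^\Sigma_{\Ric}$, and let $z=\II(e_2,e_2)$. By the Gauss equation,
\[
\Ric(e_1,e_1)=\cB(e_1,e_2)-\alpha\lambda^\Sigma_{\Ric}+\alpha\big(Hz-|\II(e_2,\cdot)|^2\big).
\]
Furthermore,
\[
|\II|^2+\alpha\big(Hz-|\II(e_2,\cdot)|^2\big)\ge(1-\alpha)z^2+\frac{(H-z)^2}{n-2}+\alpha Hz\ge c_nH^2,
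\]
where minimizing in $z$ gives $c_3=\frac34$, $c_4=\frac12$ and $c_5=\frac{349}{1216}$. In each case $c_n>a/4$. So the quadratic form
\[
c_nH^2+aHY+aY^2=c_nH^2+H(h-H)+a^{-1}(h-H)^2
\]
is positive definite in $(H,h-H)$, and is at least $\beta h^2$. We conclude by Theorem \ref{thm:conf}(iii).
\end{proof}

\subsection{Construction of the bubble}

\begin{proof}[Proof of Theorem \ref{thm:bubble}]
Let $D=4+2\pi\sqrt{2/(\beta\delta_0)}$. By Theorem \ref{thm:conf}(i), the function $\log(\lambda+|x|)$ is $C$-Lipschitz for $\tilde g$. Hence $|x|\le C_0\lambda$ along every path of length at most $D+1$ starting in $K$, for some $C_0(n)$. If $C_0\lambda\le\frac12$, the metrics $\tilde g$ and $\check g$ are comparable along such paths. Since $\check g$ is complete, the closed $D$-neighborhood of $K$ is compact. It is not all of $M$, which is noncompact.

Choose a smooth function $\tau$ with $|\tau-d(\cdot,K)|\le1$ and $|\nabla\tau|\le2$. Choose regular values $t_-\in(1,2)$ and $t_+\in(D-2,D-1)$. On the band $\{t_-<\tau<t_+\}$ set
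\[
h=\sqrt{\frac{\delta_0}{2\beta}}\,\cot\Big(\pi\frac{\tau-t_-}{t_+-t_-}\Big).
\]
Then $|\nabla h|\le\frac12\delta_0+\beta h^2$, and $h\to\pm\infty$ as $\tau\to t_\mp$.

We minimize the functional above, with the volume term measured relative to a fixed competitor, among sets that contain $\{\tau\le t_-\}$ and lie in $\{\tau<t_+\}$. As $n\le7$, there is a minimizer with smooth compact boundary inside the open band; see \cite[Proposition 2.1]{Zhu} and \cite[Proposition 12]{CL:soap}. Let $\Omega$ be its component containing $K$. By Proposition \ref{prop:second}, each component $\Sigma$ of $\partial\Omega$ satisfies
\[
\int_\Sigma\gamma|\nabla\psi|^2+\lambda^\Sigma_{\Ric}\psi^2\ge\frac{\delta_0}{2\alpha}\int_\Sigma\psi^2,\qquad\gamma=\frac4{(4-a)\alpha}.
\]
If $n=3$, take $\psi=1$ and apply the Gauss--Bonnet theorem. If $n=4$, then $\gamma=\frac43\le2$. If $n=5$, then $\gamma=\frac{512}{345}\le\frac32$. In the last two cases Theorem \ref{thm:AX} applies with $d=n-1$.
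\end{proof}

\section{Ends and Area Estimates}\label{sec:area}

We return to the metric $g$ and prove the area bound.

\begin{theorem}\label{thm:area}
There is $\lambda=\lambda(n)>0$ such that every component of $F^{-1}(B_\lambda)$ has volume at most $C$.
\end{theorem}

Let $\Omega$ be given by Theorem \ref{thm:bubble}. The set $M\setminus\overline\Omega$ has finitely many components. We call a component $E$ \emph{parabolic} if $\int_E|\nabla\chi|^2$ can be made arbitrarily small with $\chi$ Lipschitz, compactly supported in $\overline E$, and equal to $1$ on $\partial E$. Relatively compact components are parabolic.

\subsection{Harmonic functions of finite energy}
Stability prevents the energy of a harmonic function from concentrating near the origin, even in the presence of $S$.

\begin{proposition}\label{prop:bochner}
If $v$ is a harmonic function on $M$ with finite Dirichlet energy, then
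\[
\int_M|\nabla v|^2\le C\int_{\{|x|\ge1/4\}}|\nabla v|^2.
\]
\end{proposition}

\begin{proof}
Let $f=|\nabla v|$ and $t=\sqrt{n-1}$. We have $\Ric\ge-|A|^2$, so the Bochner formula and the refined Kato inequality give
\[
f\Delta f\ge t^{-2}|\nabla f|^2-|A|^2f^2
\]
in the weak sense. Multiply by $\eta^2$, with $\eta$ Lipschitz and compactly supported, and apply stability to $f\eta$. The result is
\[
\|\eta\nabla f\|\le t\|f\nabla\eta\|,
\]
where $\|\cdot\|$ is the norm of $L^2(M,g)$. We take $\eta=\chi/\rho$, with $\chi\ge0$ Lipschitz and compactly supported, and set
\[
X=\|\rho^{-1}f\chi\nabla\phi\|,\qquad Z=\|\rho^{-1}f\chi m\|,\qquad W=\|\rho^{-1}f\nabla\chi\|.
\]
By the triangle inequality,
\begin{equation}\label{eq:upper}
\|\rho^{-1}\nabla(f\chi)\|\le tX+(t+1)W.
\end{equation}

For a lower bound, let $\psi=f\chi$. Expanding $\int\rho^{-2}|\nabla\psi-t\psi\nabla\phi|^2\ge0$ and integrating by parts yields
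\[
\int\rho^{-2}|\nabla\psi|^2\ge\int\rho^{-2}\psi^2\big(-t\Delta\phi+(2t-t^2)|\nabla\phi|^2\big).
\]
Since $n-2=(t-1)(t+1)$ and $2\kappa\le\frac{12}5<1+\sqrt2\le t+1$, Theorem \ref{thm:conf}(ii) gives
\[
-t\Delta\phi-2t(t-1)|\nabla\phi|^2\ge-t\Big(1-\frac{2\kappa}{t+1}\Big)\Delta\phi\ge cm^2.
\]
Therefore $\|\rho^{-1}\nabla(f\chi)\|^2\ge t^2X^2+cZ^2$. Compare this with \eqref{eq:upper} and use $X\le\kappa Z$. We get $cZ^2\le C(ZW+W^2)$, so $Z\le CW$. As $m\ge c\rho$,
\begin{equation}\label{eq:energy}
\int f^2\chi^2\le C\int\rho^{-2}f^2|\nabla\chi|^2.
\end{equation}

Let $\zeta$ be a Euclidean cutoff that equals $1$ on $B_{1/4}$ and vanishes outside $B_{1/2}$. Let $\chi_L=(1-d_{\check g}(x_0,\cdot)/L)_+$ for a fixed $x_0\in M$. This function has compact support because $\check g$ is complete, and $|\nabla\chi_L|\le2\rho/L$ where $|x|\le\frac12$. Use $\chi=\zeta\chi_L$ in \eqref{eq:energy}, recall that $\rho\ge c$, and let $L\to\infty$.
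\end{proof}

\subsection{At most one nonparabolic component}

\begin{proposition}\label{prop:ends}
If $\lambda=\lambda(n)$ is small enough, then at most one component of $M\setminus\overline\Omega$ is nonparabolic.
\end{proposition}

\begin{proof}
Suppose that $E_1$ and $E_2$ are distinct nonparabolic components. Exhaust $M$ by smooth relatively compact domains $D_j\supset\overline\Omega$. Let $v_j$ minimize the Dirichlet energy among functions equal to $1$ on $E_1\setminus D_j$ and to $0$ on the rest of $M\setminus D_j$. Then $0\le v_j\le1$, and
\[
\|\nabla(v_i-v_j)\|^2=\|\nabla v_i\|^2-\|\nabla v_j\|^2\qquad\text{for }i<j.
\]
So a subsequence converges, locally smoothly and in energy, to a harmonic function $v$.

The function $v$ is not constant. If it were a constant $b<1$, the functions $\min\{1,2(1-v_j)/(1-b)\}$ would show that $E_1$ is parabolic. If it were $1$, the functions $\min\{1,2v_j\}$ would show that $E_2$ is parabolic.

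Put $\lambda'=C_0\lambda$, and assume $\lambda'<\frac1{16}$. Define $w=v_j-1$ on $E_1$, and $w=v_j$ on the other components of $M\setminus\overline\Omega$. Then $w$ vanishes outside $D_j$. Let $\vartheta(|x|)$ be nondecreasing, equal to $0$ for $|x|\le\lambda'$ and to $1$ for $|x|\ge2\lambda'$. By minimality, the tangential part of $\vartheta|x|^{-2}x$ has divergence at least $(n-2)\vartheta|x|^{-2}$. Integrating against $w^2$ gives the Hardy inequality
\[
\int\vartheta\,\frac{w^2}{|x|^2}\le\frac4{(n-2)^2}\int|\nabla v_j|^2.
\]

Let $\zeta$ be $0$ for $|x|\le2\lambda'$, $1$ for $|x|\ge\frac14$, and affine in $\log|x|$ in between. Testing the equation for $v_j$ with $\zeta^2w$, we obtain
\[
\int_{\{|x|\ge1/4\}}|\nabla v_j|^2\le\int|\nabla(\zeta w)|^2=\int w^2|\nabla\zeta|^2\le\frac C{\log^2(8\lambda')}\int|\nabla v_j|^2.
\]
The inequality between the outer terms passes to $v$. For small $\lambda$ it contradicts Proposition \ref{prop:bochner}.
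\end{proof}

\subsection{Proof of the area bound}

\begin{proof}[Proof of Theorem \ref{thm:area}]
Fix $\lambda$ as in Proposition \ref{prop:ends}. Let $K$ be a compact connected subset of a component of $F^{-1}(B_\lambda)$, and let $\Omega\supset K$ be as above. Let $E$ be the nonparabolic component of $M\setminus\overline\Omega$, or $E=\varnothing$ if there is none.

The boundary $\Sigma=\partial E$ has at most one component. Otherwise, since $\Omega$ and $E$ are connected, some loop would cross a component of $\Sigma$ exactly once, which is impossible in a simply connected manifold. By Theorem \ref{thm:bubble} and the bound $\rho\ge c$, the $g$-volume of $\Sigma$ is at most $C$.

All other components are parabolic. So there are compactly supported Lipschitz functions $\chi_j$ on $M\setminus E$ with $\chi_j=1$ on $\overline\Omega$ and $\int|\nabla\chi_j|^2\to0$. The tangential part of $x$ has divergence $n$ and length at most $1$. Hence
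\[
n\int_{M\setminus E}\chi_j^2\le\Vol(\Sigma)+2\int_{M\setminus E}|\chi_j||\nabla\chi_j|\le C+\int_{M\setminus E}\chi_j^2+o(1).
\]
It follows that $\Vol(K)\le C$. Let $K$ exhaust the component.
\end{proof}

\section{Removable Singularities}\label{sec:proofs}

We keep the assumptions of Section \ref{sec:not}, with $\lambda=\lambda(n)$ now fixed. Let $M_0$ be a component of $F^{-1}(B_\lambda)$. The first step is to show that $S$ is negligible for $M_0$. Set
\[
\omega=\frac{n-2}n,\qquad q_0=2+2\omega.
\]
Note that $n-q_0\ge\frac13>s$.

\begin{lemma}\label{lem:cutoff}
The map $F:M_0\to B_\lambda\setminus S$ is proper. There are Lipschitz functions $0\le\chi_j\le1$ that vanish near $S\cap\overline{B_{\lambda/2}}$, converge to $1$ on $M_0$, and satisfy $\int_{M_0}|\nabla\chi_j|^{q_0}\to0$.
\end{lemma}

\begin{proof}
Suppose that a divergent sequence in $M_0$ has images converging in $B_\lambda\setminus S$. Then a subsequence consists of the centers of disjoint, relatively compact intrinsic balls of a fixed radius $t$. By monotonicity each ball has volume at least $ct^n$, contradicting Theorem \ref{thm:area}. So the map is proper.

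Let $\zeta\in C_c^\infty(B_\lambda)$ and $L>0$. Since $\phi\to\infty$ at $S$, the function $\zeta^2(1-\phi/L)_+$ has compact support in $M_0$. Testing $-\Delta\phi\ge c|\nabla\phi|^2$ with it gives
\[
\int\zeta^2(1-\phi/L)_+|\nabla\phi|^2\le C\int(1-\phi/L)_+|\nabla\zeta|^2.
\]
As $\phi$ is bounded below and $M_0$ has finite volume, letting $L\to\infty$ shows that $\int\zeta^2|\nabla\phi|^2<\infty$.

The functions $\min\{1,(2-\phi/L)_+\}$ vanish near $S$ and tend to $1$. By what we just proved, their energy on the preimage of any compact subset of $B_\lambda$ tends to zero. Using them as cutoffs in the first variation formula shows that $M_0$ defines a stationary varifold in $B_\lambda$. The monotonicity formula now gives
\[
\Vol\big(M_0\cap F^{-1}(B_t(y))\big)\le Ct^n\qquad\text{for }|y|\le\tfrac\lambda2,\ t\le\tfrac\lambda4.
\]

Finally, cover $S\cap\overline{B_{\lambda/2}}$ by finitely many balls $B_{t_i}(z_i)$ centered on this set, with $\sum t_i^{n-q_0}$ arbitrarily small. Take standard cutoffs that vanish on $B_{t_i}(z_i)$ and equal $1$ outside $B_{2t_i}(z_i)$. Their minimum $\chi$ satisfies $\int|\nabla\chi|^{q_0}\le C\sum t_i^{n-q_0}$.
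\end{proof}

\begin{proposition}\label{prop:curv}
We have $|A|\le C$ on $M_0\cap F^{-1}(B_{\lambda/16})$.
\end{proposition}

\begin{proof}
Let $v=(1+|A|^2)^{1/2}$ and $w=v^\omega$. Simons' identity, with the refined Kato inequality of \cite{SSY}, gives $v\Delta v\ge\frac2n|\nabla v|^2-|A|^2v^2$. Hence
\[
\Delta w\ge-\omega|A|^2w.
\]
For $k\ge1$ and $L\ge1$, put $f=w\min\{w,L\}^{k-1}$. Test this inequality with $\eta^2f^2/w$, where $\eta\ge0$ is Lipschitz with compact support in $M_0$. Treating the sets $\{w<L\}$ and $\{w>L\}$ separately, we find
\begin{equation}\label{eq:cacc}
\frac{2k-1}{k^2}\int\eta^2|\nabla f|^2\le\omega\int|A|^2f^2\eta^2+2\int\eta f|\nabla\eta||\nabla f|.
\end{equation}
For $k=1$ and for $k=\frac{13}5$ we have $(2k-1)/k^2>\frac35\ge\omega$. For these two values, \eqref{eq:cacc} and stability imply
\begin{equation}\label{eq:ssy}
\int v^2f^2\eta^2\le C\int f^2(|\nabla\eta|^2+\eta^2).
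\end{equation}
For every $k\ge1$, \eqref{eq:cacc} and the Michael--Simon inequality \cite{MS} imply
\begin{equation}\label{eq:moser}
\Big(\int(f\eta)^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\le Ck^2\int f^2\big(|A|^2\eta^2+|\nabla\eta|^2\big).
\end{equation}

First take $k=1$ and $\eta=(\zeta\chi_j)^{q_0/2}$ in \eqref{eq:ssy}, where $\zeta$ is a Euclidean cutoff supported in $B_{\lambda/2}$ and equal to $1$ on $B_{\lambda/4}$. Since $v^2w^2=v^{q_0}$, H\"older's inequality gives
\[
\int(v\zeta\chi_j)^{q_0}\le C\int\big(|\nabla(\zeta\chi_j)|+\zeta\chi_j\big)^{q_0}\le C+o(1).
\]
So $\int_{\{|x|<\lambda/4\}}v^{q_0}\le C$. Because $w^2=v^{q_0-2}$, another application of H\"older's inequality shows that
\[
\int_{\{|x|<\lambda/4\}}w^2|\nabla\chi_j|^2\to0.
\]
For fixed $L$ we have $f\le L^{k-1}w$. Replacing $\eta$ by $\eta\chi_j$ and letting $j\to\infty$, we conclude that \eqref{eq:ssy} and \eqref{eq:moser} hold for all Euclidean cutoffs $\eta$ supported in $B_{\lambda/4}$, whether or not they vanish on $S$. All the integrals involved are finite.

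Next take $k=\frac{13}5$, and let $q_1=2+2\omega k$. For $n=3,4,5$, this equals $\frac{56}{15}$, $\frac{23}5$, $\frac{128}{25}$ respectively, so $q_1>n$. Let $\zeta$ now be supported in $B_{\lambda/4}$ and equal to $1$ on $B_{\lambda/8}$. With $\eta=\zeta^{q_1/2}$, inequality \eqref{eq:ssy} gives
\[
\int v^2f^2\zeta^{q_1}\le C_1\int f^2\zeta^{q_1-2}.
\]
The part of the right side where $v^2\zeta^2\ge2C_1$ can be absorbed on the left. Elsewhere $f^2\zeta^{q_1-2}\le(v\zeta)^{q_1-2}\le C$. Letting $L\to\infty$, we obtain
\[
\int_{\{|x|<\lambda/8\}}v^{q_1}\le C.
\]

Thus the potential $|A|^2$ in \eqref{eq:moser} is bounded in $L^{q_1/2}$, with $q_1/2>n/2$. Moser iteration applied to \eqref{eq:moser}, as in \cite[Sections 8.5--8.6]{GT}, bounds $w$ on $\{|x|<\lambda/16\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $x_0\in M$, and consider the ball with center $F(x_0)$ and radius $\frac12(1-|F(x_0)|)$. Pass to the universal cover of the component of its preimage that contains $x_0$, and rescale the ball to $B_1$. The assumptions of Section \ref{sec:not} then hold, and Proposition \ref{prop:curv} gives the curvature estimate at $x_0$.

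For the extension, translate and rescale so that $F(x_0)=0$ and $|A|\le C$ on $F^{-1}(B_{1/2})$. Write points as $(z,h)$, with $z$ in the tangent plane at $x_0$ and $h\in\R$. Let $D$ be the disc of a small radius $t_0(n)$ in that plane. Let $S'$ be the projection to the plane of
\[
S\cap\{|h|\le|z|\le t_0\}.
\]
This is a compact set that does not contain $0$. Let $Z$ be the set of $z\in D$ for which the segment $[0,z]$ meets $S'$. Then $Z$ is closed in $D$ and $\cH^{1+s}(Z)=0$. In particular, $\cH^{n-1}(Z)=0$.

By the curvature bound and completeness outside $S$, each segment $[0,z]$ with $z\in D\setminus Z$ lifts to a path from $x_0$ along which $M$ has slope at most $1$. So $M$ contains the graph of a function on $D\setminus Z$ with bounded first and second derivatives. Almost every line in each direction misses $Z$. The function therefore extends to a $C^{1,1}$, hence smooth, solution of the minimal surface equation on $D$.

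The lift of its graph to $M$ is defined over $D\setminus Z$, and is Lipschitz for the same reason. By completeness outside $S$, it extends to every point of the graph that is not in $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lam}]
The universal cover of each leaf is two-sided and complete outside $S$. If these covers are stable, Theorem \ref{thm:main} gives a minimal graph through each point of $\cL$, with locally uniform size and curvature bounds, whose part outside $S$ lies in a leaf. Taking limits gives such a graph through each point of the closure of $\cL$.

Suppose that two of these graphs meet at a point without coinciding near it. By the maximum principle they cross along a set of positive $\cH^{n-1}$ measure. They then cross outside $S$, which is impossible in a lamination. The closure is therefore a lamination, by the usual construction of charts \cite[Appendix B]{CM4}.

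For general $\cL$, the limit leaves form a closed sublamination. Compact domains in the universal cover of a limit leaf lift to nearby disjoint sheets of $\cL$. The normalized heights of these sheets converge to a positive Jacobi field, so the cover is stable, and the first part applies.
\end{proof}

\section{Quadratic Curvature Decay}\label{sec:decay}

In this section $M$ is as in Theorem \ref{thm:decay}, and constants may depend on $\Lambda$. Write $\langle x\rangle=1+|x|$. Choose $\tau>0$ so small that, for each $x\in M$, the intrinsic ball of radius $10\tau\langle x\rangle$ about $x$ is a graph of slope at most $1/100$. We call $(x,y)\in M\times M$ an \emph{$\eps$-pair} if
\[
|x-y|\le\eps\langle x\rangle\qquad\text{and}\qquad d_M(x,y)\ge\tau\langle x\rangle.
\]

\subsection{Nearby sheets are almost flat}

\begin{lemma}\label{lem:blow}
Let $M_j$ satisfy the hypotheses of Theorem \ref{thm:decay} with a fixed $\Lambda$. Let $(x_j,y_j)$ be $\eps_j$-pairs in $M_j$, with $\eps_j\to0$, and rescale $M_j$ by $\langle x_j\rangle^{-1}$. After passing to a subsequence, there is a hyperplane $P$ such that:
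\begin{enumerate}
\item[(i)] the sheets through $x_j$ and $y_j$ contain disjoint graphs over an exhaustion of $P\setminus\{0\}$, both converging smoothly to $P\setminus\{0\}$;
\item[(ii)] the normalized differences of these graphs converge to a positive function $c_1+c_2|z|^{2-n}$, with $c_1,c_2\ge0$.
\end{enumerate}
If $0\notin P$ or if $\langle x_j\rangle$ is bounded, then the graphs are defined over an exhaustion of all of $P$, and $c_2=0$.
\end{lemma}

\begin{proof}
By the curvature bound, the rescaled hypersurfaces subconverge to a minimal lamination of $\R^{n+1}\setminus\{0\}$, or of $\R^{n+1}$ if $\langle x_j\rangle$ is bounded. Consider the leaf through the common limit of the rescaled points $x_j$ and $y_j$.

Over compact connected domains in its universal cover, the two sheets are normal graphs for large $j$. If the two graph functions agreed at one point, they would agree everywhere by embeddedness. This would contradict $d_{M_j}(x_j,y_j)\ge\tau\langle x_j\rangle$. So their difference has a sign, and by the Harnack inequality it converges, after normalization, to a positive Jacobi field.

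Corollary \ref{cor:bernstein} now shows that the leaf is a hyperplane or a punctured hyperplane. Both are simply connected, as $n\ge3$, and (i) follows. The Jacobi field is a positive harmonic function, so (ii) and the last assertion follow from the theorems of B\^ocher and Liouville.
\end{proof}

A \emph{slice of radius $R\ge1$} is a compact component of $M\cap\partial B_R$ along which $|\langle x,\nu\rangle|\le R/100$ and $\nu$ stays within $1/100$ of a constant vector. It is a graph over a great sphere. The \emph{gap} of two distinct slices of radius $R$ is their distance divided by $R$. If the gap is a small number $\eps$, their closest points form an $\eps$-pair, by the choice of $\tau$. We move slices from one radius to another by the flow of $\nabla|x|/|\nabla|x||^2$.

\begin{lemma}\label{lem:out}
There is $\eps_1>0$ such that two slices of radius $R$ with gap at most $\eps_1$ flow to slices of radius $2^iR$ for every $i\ge1$, with gaps tending to zero. In particular, they bound two distinct unbounded components of $M\setminus B_R$. Neither slice bounds a compact domain in $M\cap\overline{B_R}$.
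\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:blow} to a sequence of pairs of slices with gaps tending to zero. The distance from $P$ to the origin is at most $1/100$ of the limiting radius of the slices. So the two graphs are transverse to the spheres of radii between $R$ and $2R$, and they meet $\partial B_{2R}$ in slices.

The function in Lemma \ref{lem:blow}(ii) is radially nonincreasing. Hence the new gap is at most $\frac12+o(1)$ times the old one. For small $\eps_1$, each doubling of the radius therefore multiplies the gap by at most $\frac34$, and we can iterate.

Let $\gamma_i$ be the slice of radius $R_i=2^iR$ obtained from one of the two. Since the gaps tend to zero, Lemma \ref{lem:blow} gives
\[
\limsup_{i\to\infty}R_i^{1-n}\Vol(\gamma_i)\le\Vol(\mathbf S^{n-1}).
\]
Suppose that $\gamma_0$ bounds a compact domain in $M\cap\overline{B_R}$. By connectedness, $M$ is the union of that domain and the annulus swept out by $\gamma_0$. Then $M$ meets $\partial B_{R_1}$ only in $\gamma_1$, although the second slice also flows to that radius. This is a contradiction.
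\end{proof}

The last assertion of Lemma \ref{lem:out} rules out the exceptional case of Lemma \ref{lem:blow}. In that case, the two graphs would meet a sphere of large fixed rescaled radius in slices that bound discs and have gap tending to zero. Thus, in Lemma \ref{lem:blow},
\begin{equation}\label{eq:central}
\text{we always have }\ \langle x_j\rangle\to\infty\ \text{ and }\ 0\in P.
\end{equation}
Arguing by contradiction with Lemma \ref{lem:blow} and \eqref{eq:central}, we immediately obtain the following.

\begin{lemma}\label{lem:in}
There is $\eps_2\in(0,\eps_1)$ such that, if two slices of radius $R$ have gap at most $\eps_2$, then $R\ge4$ and they flow inward to slices of radius $R/2$.
\end{lemma}

\subsection{Counting sheets}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Let $R\ge1$. Let $B'$ be a Euclidean ball of radius $\eps R$ centered in $\{R/2\le|x|\le R\}$, or in $\overline{B_1}$ if $R=1$. Here $\eps>0$ is a small constant. Suppose that $x_1,\dots,x_N\in M\cap B'$ have pairwise intrinsic distances at least $3\tau R$. We claim that
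\begin{equation}\label{eq:count}
N\le C\min\{k,1+\log R\}.
\end{equation}

We may assume that $N\ge2$. Any two of the points form a $C\eps$-pair. If $\eps$ is small, Lemma \ref{lem:blow} and \eqref{eq:central} show that the sheets through them meet $\partial B_R$ in $N$ distinct slices, with pairwise gaps at most $\eps_2$. They also show that these slices are graphs over a common great sphere. By Lemma \ref{lem:out}, $N\le k$.

The slices are linearly ordered, and consecutive ones bound $N-1$ disjoint bands in $\partial B_R$. Flow each consecutive pair inward, halving the radius each time, until the gap first exceeds $\eps_2$. By Lemma \ref{lem:in}, this happens at some radius $t=2^{-i}R\ge2$. The band between the two slices of radius $t$ then contains a spherical ball of radius $\eps_2t/2$.

Consider two different pairs that stop at the same radius $t$. Between the radii $t$ and $R$, their distinct slices move by isotopy and remain disjoint. Their bands are disjoint at radius $R$, so they are disjoint at radius $t$. Consequently at most $C\eps_2^{-n}$ pairs stop at each $t$. There are at most $\log_2R$ possible values of $t$, and \eqref{eq:count} follows.

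Now take a maximal collection of points $x_i$. The set $M\cap B'$ is covered by $N$ intrinsic balls of radius $3\tau R$, each of which is a relatively compact graph of volume at most $CR^n$. Boundedly many balls $B'$ cover each dyadic annulus, and likewise $\overline{B_1}$. Hence $M$ is properly embedded, and summing \eqref{eq:count} over dyadic radii gives the volume estimate.
\end{proof}

\end{document}
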